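\documentclass{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{U}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}

\title{On the local rigidity of abelian actions without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Two commuting, real-analytic, volume-preserving diffeomorphisms of a five-dimensional nilmanifold are constructed such that every nearby pair of commuting smooth diffeomorphisms is smoothly conjugate to a member of an explicit compact family of affine pairs. All maps in the family have zero entropy. Unlike in earlier rigidity theorems for elliptic and parabolic actions of $\Z^k$, nothing is assumed about the rotation vectors or the invariant measures of the perturbation, and no parameters are excluded. The reason is arithmetic: commutativity confines the frequency to the circle $x^2+y^2=3$, which has no rational points, and all frequencies on this circle satisfy the same Diophantine condition. It follows that $\Z^k$ has a stably minimal and stably uniquely ergodic action for every $k\geq 2$. In addition, the action is extended to a planar crystallographic group and the extension is shown to be locally rigid in the strict sense. Hyperbolicity is therefore not necessary for the local rigidity of a faithful, minimal action of a virtually abelian group.
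\end{abstract}

\maketitle

\section{Introduction}

A smooth action of a finitely generated group is locally rigid if every nearby action is obtained from it by a smooth change of coordinates (see the survey \cite{Fisher}). Two sources of this behavior are well understood. The first is the size of the group: isometric actions of Kazhdan groups are locally rigid \cite{FisherMargulis}. The second is hyperbolicity. It drives the rigidity theorems for Anosov and partially hyperbolic actions of $\Z^k$ \cite{KatokSpatzier,DK1}, and those for solvable groups acting on the circle \cite{BurslemWilkinson}. Stable ergodicity has the same two sources, with \cite{DolgopyatKrikorian} and \cite{GPS} as the respective prototypes.

For abelian groups only the second source is available, and a basic problem is whether it is indispensable. Without hyperbolicity, the known theorems for $\Z^k$ are conditional. Moser \cite{Moser} linearized commuting circle maps close to rotations, provided that their rotation numbers are simultaneously Diophantine. Damjanovi\'c and Katok \cite{DK2} began the study of parabolic actions with a model $\R^2$-action. They obtained a conjugacy for one parameter value in each transversal family of perturbations, and Damjanovi\'c and Tanis \cite{DT} proved a result of this type for discrete actions on Heisenberg nilmanifolds. Damjanovi\'c, Fayad and Saprykina \cite{DFS} treated parabolic affine $\Z^2$-actions on tori, for almost every translation part and for volume-preserving perturbations with prescribed averages. The only unconditional results that we know of concern connected groups. They are due to Wang \cite{Wang}, and apply to certain unipotent actions of high rank on quotients of semisimple Lie groups.

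The conditions in these theorems cannot simply be dropped. For instance, two affine maps $x\mapsto A_jx+b_j$ of the $d$-torus, with $A_1A_2=A_2A_1$, commute exactly when
$$ (A_1-I)b_2-(A_2-I)b_1\in\Z^d. $$
This condition is linear, so its rational solutions are dense. Every such action can therefore be perturbed to one with finite orbits, and any Diophantine hypothesis is destroyed on the way.

In this paper we use a manifold on which the commutation relation is \emph{quadratic}. A quadratic equation may have real solutions and no rational ones. When this happens, the perturbation has no way of reaching a resonance. The principle of protecting a Diophantine frequency by a conservation law goes back to Herman \cite{Herman}, who used the cohomology class of a symplectic form and had to restrict to Hamiltonian perturbations. Group relations constrain rotation vectors in the work of Wilkinson and Xue \cite{WilkinsonXue}, where the group contains an Anosov map. Here the only constraint on the perturbation is that its two generators commute.

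\subsection{Contributions}
We show that hyperbolicity is not indispensable. The results are the following.
\begin{enumerate}[(i)]
\item There is a compact family of affine $\Z^2$-actions with zero entropy on a closed five-manifold such that \emph{every} small smooth perturbation of a member is smoothly conjugate to a member (Theorem~\ref{thm:main}).
\item These actions are stably minimal and stably uniquely ergodic. Hence $\Z^k$ has such actions for every $k\geq2$ (Theorem~\ref{thm:stable} and Corollary~\ref{cor:Zk}).
\item The symmetry group of the square lattice, which contains $\Z^2$ with index eight, has a faithful, minimal action with zero entropy that is locally rigid (Theorem~\ref{thm:crystal}).
\end{enumerate}
To our knowledge, each of the three is the first example of its kind. Perturbations are required to be small in $C^r$ for one fixed, large $r$. We make no claim about the $C^1$ topology.

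The iteration that we use is the standard KAM scheme for commuting maps \cite{Moser,DK1}. The new ingredients are the construction of the family and a solution of the linearized problem that is uniform over all of it.

\subsection{Paper outline}
The first part contains the rigidity theorem for $\Z^2$. Section~\ref{sec:problem} fixes the terminology and Section~\ref{sec:action} describes the action. Its Koopman operators are decomposed in Section~\ref{sec:spectral}, the linearized problem is solved in Section~\ref{sec:linear}, and the iteration is carried out in Section~\ref{sec:iteration}. The second part draws the consequences. Section~\ref{sec:stable} deals with stable minimality and Section~\ref{sec:crystal} with the crystallographic group. Section~\ref{sec:conclusions} lists what remains open.

\part{Theory: A family of parabolic actions that absorbs all of its perturbations}

Apart from elementary number theory, this part uses only the Schr\"odinger model of the Heisenberg group and the usual calculus inequalities for $C^s$ norms. Both are recalled where they are needed.

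\section{Problem formulation}\label{sec:problem}

Let $M$ be a closed, connected manifold of positive dimension and let $W$ be a finitely generated group. An \emph{action} is a homomorphism $\rho:W\to\mathrm{Diff}^\infty(M)$, and \emph{smooth} means $C^\infty$. Two actions are $C^r$-close if they are $C^r$-close on a fixed finite generating set. We identify an action of $\Z^2$ with a pair of commuting diffeomorphisms. An action $\rho$ is called:
\begin{enumerate}[(i)]
\item \emph{locally rigid} if, for some $r$, every action sufficiently $C^r$-close to $\rho$ is smoothly conjugate to $\rho$;
\item \emph{locally rigid relative to a family} $\F$ of actions if, for some $r$, every action sufficiently $C^r$-close to $\rho$ is smoothly conjugate to a member of $\F$;
\item \emph{stably minimal} (respectively \emph{stably uniquely ergodic}) if, for some $r$, every action sufficiently $C^r$-close to $\rho$ has only dense orbits (respectively exactly one invariant probability measure).
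\end{enumerate}
We say that $\rho$ has \emph{zero entropy} if every $\rho(g)$ has zero topological entropy.

The problem has two forms. Firstly, can a $\Z^k$-action with zero entropy be stably minimal, and locally rigid relative to a finite-dimensional family of algebraic actions? Secondly, can a faithful, minimal action of a virtually abelian group be locally rigid if it has zero entropy? We answer both questions in the affirmative.

\section{The proposed action}\label{sec:action}

We identify $\R^2$ with $\C$ and write
$$ \langle z,z'\rangle:=\mathrm{Re}(\bar zz'),\qquad \omega(z,z'):=\mathrm{Im}(\bar zz')=\langle iz,z'\rangle. $$

\subsection{Why a nilmanifold?}
Any two translations $z\mapsto z+a_1$ and $z\mapsto z+a_2$ of the torus $\C/\Z[i]$ commute. Their lifts to a bundle over the torus need not commute, so a bundle imposes equations on $(a_1,a_2)$. We combine two bundles:
\begin{enumerate}[(i)]
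\item a two-torus, on which the lifts act by $y\mapsto y+z$ and $y\mapsto y+iz$, imposes the linear condition $a_2-ia_1\in\Z[i]$;
\item a circle bundle of Euler number one imposes the quadratic condition $\omega(a_1,a_2)\in\Z$.
\end{enumerate}
The integers in these conditions cannot change under a small perturbation. If they equal $0$ and $N$, then $a_2=ia_1$ and $|a_1|^2=N$.

\subsection{The construction}
Let $G=\C\times\R\times\C$ with the group law
$$ (z,w,y)\cdot(z',w',y'):=\left(z+z',\ w+w'+\tfrac12\omega(z,z'),\ y+y'\right). $$
This is the product of the Heisenberg group with $\R^2$. In these coordinates the exponential map is the identity, so we identify the Lie algebra $\g$ with $G$. Set
$$ \Gamma:=\left\{(p+iq,w,y)\ :\ p,q\in\Z,\ \ w\in\tfrac12pq+\Z,\ \ y\in\Z[i]\right\},\qquad M:=G/\Gamma, $$
and let $\mu$ be the Haar probability measure on $M$. We call $z$ the \emph{horizontal} and $(w,y)$ the \emph{vertical} component. The vertical translations form a three-torus that acts freely on $M$, with quotient the \emph{base} $\C/\Z[i]$.

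Put $\gamma_1:=1$ and $\gamma_2:=i$. Given $(a_j,c_j,b_j)\in G$, define
\begin{equation}\label{eq:maps}
f_j(z,w,y):=\left(z+a_j,\ w+c_j+\tfrac12\omega(a_j,z),\ y+\gamma_jz+b_j\right),\qquad j=1,2.
\end{equation}
The map $f_j$ is the automorphism $(z,w,y)\mapsto(z,w,y+\gamma_jz)$, which preserves $\Gamma$, followed by a left translation. It therefore induces a real-analytic diffeomorphism of $M$ that preserves $\mu$. For $v\in G$ and $x\in M$ we have
\begin{equation}\label{eq:derivative}
f_j(v\cdot x)=(D_jv)\cdot f_j(x),\qquad D_j(z,w,y):=\left(z,\ w+\omega(a_j,z),\ y+\gamma_jz\right).
\end{equation}
By \eqref{eq:maps}, the map $f_1\circ f_2$ equals $f_2\circ f_1$ followed by the vertical translation by
$$ \left(0,\ \omega(a_1,a_2),\ a_2-ia_1\right). $$
For a positive integer $N$, let $\F_N$ be the set of pairs $f=(f_1,f_2)$ with
\begin{equation}\label{eq:family}
a_1=a,\qquad a_2=ia,\qquad |a|^2=N,
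\end{equation}
and with arbitrary $b_j,c_j$. Since $(0,N,0)$ is a central element of $\Gamma$, every $f\in\F_N$ is an action of $\Z^2$ on $M$. The family $\F_N$ is parameterized by a seven-dimensional torus.

\subsection{Overview}
The main result is the following. The smallest admissible value of $N$ is $3$.

\begin{theorem}[Rigidity of the family]\label{thm:main}
Suppose that $N$ is not a sum of two squares. There is an integer $r$ with the following property. Let $f\in\F_N$, and let $F=(F_1,F_2)$ be a pair of commuting smooth diffeomorphisms of $M$ that is sufficiently $C^r$-close to $f$. Then there exist a smooth diffeomorphism $H$ and a pair $f'\in\F_N$ such that
$$ H^{-1}\circ F_j\circ H=f'_j,\qquad j=1,2. $$
Moreover, $H\to\mathrm{id}$ in $C^1$ and $f'\to f$ as $F\to f$ in $C^r$.
\end{theorem}

The proof is completed in Section~\ref{sec:iteration}. Each step of the iteration removes the oscillating part of the perturbation by a change of coordinates, and removes its average by moving within $\F_N$. We have no control over where in $\F_N$ this leads, so all estimates have to hold on the whole family.

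For the rest of this part, $N$ is not a sum of two squares and $f\in\F_N$. The notation $A\lesssim B$ means $A\leq CB$, where $C$ depends only on $N$ and on the orders of the norms involved.

\section{Decomposition of the Koopman operators}\label{sec:spectral}

The Koopman operators $U_j\varphi:=\varphi\circ f_j$ are commuting unitary operators on $L^2(M,\mu)$. For $v\in\g$, define the vector field $X_v$ by
$$ (X_v\varphi)(x):=\frac{\dd}{\dd t}\Big|_{t=0}\varphi\big((tv)\cdot x\big). $$
The standard basis of $\g$ gives a frame on $M$. We use it to define the $C^s$ norms $|\cdot|_s$ and the $L^2$ Sobolev norms $\|\cdot\|_s$ for integers $s\geq0$, and we write $\|\cdot\|=\|\cdot\|_0$. As $\dim M=5$,
\begin{equation}\label{eq:sobolev}
\|\varphi\|_s\lesssim|\varphi|_s\lesssim\|\varphi\|_{s+3}.
\end{equation}
By \eqref{eq:derivative} we have $X_vU_j=U_jX_{D_jv}$. In particular, $U_j$ is bounded in each of these norms, uniformly over $\F_N$.

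The vertical torus commutes with the $U_j$ and the $X_v$. Its characters give a decomposition
$$ L^2(M,\mu)=\bigoplus_{(n,m)\in\Z\times\Z[i]}\Hi_{n,m}, $$
where the translation by $(0,w,y)$ acts on $\Hi_{n,m}$ as the scalar $\exp\big(2\pi i(nw+\langle m,y\rangle)\big)$. The summands are invariant under the $U_j$ and orthogonal in every Sobolev norm. Let $\Sm_{n,m}:=\Hi_{n,m}\cap C^\infty(M)$.

The hypothesis on $N$ enters only through the inequality
\begin{equation}\label{eq:arithmetic}
\big|N|k|^2-|l|^2\big|\geq1\qquad\text{for all }(k,l)\in\Z[i]^2\setminus\{(0,0)\}.
\end{equation}
Indeed, by the two-squares theorem some prime $p\equiv3\pmod 4$ divides $N$ to an odd power, while it divides every nonzero sum of two squares to an even power. We apply \eqref{eq:arithmetic} once on the base and once in the fibers.

\subsection{Functions on the base}
The space $\Hi_{0,0}$ has the basis $\exp(2\pi i\langle k,z\rangle)$, $k\in\Z[i]$. These are joint eigenfunctions of the $U_j$, with eigenvalues $\lambda_j(k):=\exp(2\pi i\langle k,a_j\rangle)$.

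\begin{lemma}[Uniform Diophantine condition]\label{lem:diophantine}
For every $k\neq0$ we have $\max_{j}|\lambda_j(k)-1|\gtrsim|k|^{-1}$.
\end{lemma}

\begin{proof}
Note that $\bar ka=\langle k,a_1\rangle-i\langle k,a_2\rangle$. The left-hand side is thus comparable to $|\bar ka-l|$, where $l$ is a Gaussian integer nearest to $\bar ka$. Since $|l|\leq\sqrt N|k|+1$, inequality \eqref{eq:arithmetic} gives
$$ |\bar ka-l|\geq\big|\sqrt N|k|-|l|\big|\geq\frac1{\sqrt N|k|+|l|}\geq\frac1{3\sqrt N|k|}. \qedhere $$
\end{proof}

\subsection{Functions that oscillate along the fibers}\label{sec:fibers}
Fix $(n,m)\neq(0,0)$ and put $\nu:=|m|+\sqrt N|n|\geq1$. For $e\in\C$, let $P_e$ be the self-adjoint operator $(2\pi i)^{-1}X_{(e,0,0)}$ on $\Hi_{n,m}$. The next lemma says that $U_1$ and $U_2$ translate the horizontal frequency in two independent directions.

\begin{lemma}[Independent shifts]\label{lem:shifts}
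Let $u_1:=ina+m$ and $u_2:=i(ina-m)$. Then, on $\Sm_{n,m}$,
\begin{equation}\label{eq:shift}
P_eU_j=U_j\big(P_e+\langle u_j,e\rangle\big).
\end{equation}
Furthermore, $|\omega(u_1,u_2)|\geq1$ and $\nu^{-1}\leq|u_j|\leq\nu$.
\end{lemma}

\begin{proof}
We have $D_j(e,0,0)=(e,\omega(a_j,e),\gamma_je)$. Hence $X_vU_j=U_jX_{D_jv}$ gives \eqref{eq:shift}, with the constant
$$ n\,\omega(a_j,e)+\langle m,\gamma_je\rangle=\langle ina_j+\bar\gamma_jm,\ e\rangle=\langle u_j,e\rangle. $$
Next,
$$ \omega(u_1,u_2)=\langle ina+m,\ ina-m\rangle=Nn^2-|m|^2, $$
which has modulus at least one by \eqref{eq:arithmetic}. Clearly $|u_j|\leq\nu$, and the lower bound follows from $|u_1||u_2|\geq1$.
\end{proof}

We also need a concrete model. Let $|e|=1$, and put $T:=P_e$ and $Q:=P_{ie}$. If $n=0$, then Fourier series identify $\Sm_{n,m}$ with the rapidly decreasing functions on $\Z[i]$, and $T,Q$ with multiplication by linear functions. If $n\neq0$, then $\Hi_{n,m}$ is a sum of $|n|$ copies of the Schr\"odinger representation \cite[Ch.~1]{Folland}. In that case $\Sm_{n,m}$ is the space of $\C^{|n|}$-valued Schwartz functions of $t\in\R$, the operator $T$ is multiplication by $t$, and $Q$ is a multiple of $\dd/\dd t$. In both cases, if $b$ is a smooth function on $\R$ that is bounded with all its derivatives, then $b(T)$ preserves $\Sm_{n,m}$ and
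\begin{equation}\label{eq:commutator}
Q\,b(T)=b(T)\,Q+\frac{n}{2\pi i}\,b'(T).
\end{equation}
Vertical derivatives act on $\Sm_{n,m}$ as scalars, the largest of which is comparable to $\nu$. The commutator $[Q,T]$ is a scalar of modulus at most $\nu$. Consequently,
\begin{equation}\label{eq:norm}
\|\varphi\|_s\ \lesssim\sum_{o+p+q\leq s}\nu^{o}\,\|T^pQ^q\varphi\|\ \lesssim\ \|\varphi\|_s,\qquad\varphi\in\Sm_{n,m},
\end{equation}
uniformly in $n$, $m$ and $e$.

\section{The linearized problem}\label{sec:linear}

Using the frame, we regard vector fields as functions $h:M\to\g$. By \eqref{eq:derivative}, the pull-back under $f_j$ is
$$ \V_jh:=D_j^{-1}(h\circ f_j). $$
For a vector field $h$ and a pair of vector fields $\varphi=(\varphi_1,\varphi_2)$, define
\begin{equation}\label{eq:delta}
\delta h:=\big((\V_1-I)h,\ (\V_2-I)h\big),\qquad \delta\varphi:=(\V_1-I)\varphi_2-(\V_2-I)\varphi_1.
\end{equation}
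The same formulas with $U_j$ in place of $\V_j$ define operators on functions and on pairs of functions, which we denote by $\partial$. Note that $\delta\delta=0$ and $\partial\partial=0$. Finally, a vector field $h$ determines the map
$$ \Exp h:M\to M,\qquad x\mapsto h(x)\cdot x, $$
which is a left translation if $h$ is constant. For a pair $\varphi$ we write $f\circ\Exp\varphi:=(f_1\circ\Exp\varphi_1,\ f_2\circ\Exp\varphi_2)$.

\begin{theorem}[Uniform splitting]\label{thm:splitting}
Let $\sigma:=139$. For every pair $\varphi$ of smooth vector fields with $|\varphi|_0$ sufficiently small, there exist a smooth vector field $h$ and a pair $c$ of constant vector fields such that $f\circ\Exp c\in\F_N$ and
$$ |c|\lesssim|\varphi|_0,\qquad |h|_s\lesssim|\varphi|_{s+\sigma}\quad(s\geq0),\qquad |\varphi-\delta h-c|_0\lesssim|\delta\varphi|_\sigma+|\varphi|_0^2. $$
\end{theorem}

We give the proof at the end of this section, after two lemmas. It matters that the loss of derivatives in the bound on $h$ does not depend on $s$; such a bound is called \emph{tame}. For the remainder, any finite loss will do.

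\subsection{A model example}
Let $U$ be the shift $(U\varphi)(t)=\varphi(t-1)$ on rapidly decreasing sequences. The equation $(U-I)h=\varphi$ has the two formal solutions
$$ -\sum_{\ell\geq0}U^\ell\varphi\qquad\text{and}\qquad\sum_{\ell<0}U^\ell\varphi. $$
The first decays as $t\to-\infty$ and the second as $t\to+\infty$. If we use each of them on the half-line where it decays, we get a rapidly decreasing sequence $K\varphi$. It need not solve the equation, but it does so whenever a rapidly decreasing solution exists. In other words, $K(U-I)=I$. A second commuting operator can then be used to show that the obstruction to solvability is small. This is the ``higher rank trick'', as used in \cite{DK1,DFS}. The version below treats the Fourier modes ($n=0$) and the Schr\"odinger modes ($n\neq0$) at once.

\subsection{Scalar functions}

\begin{lemma}[Left inverses]\label{lem:inverse}
Let $(n,m)\neq(0,0)$ and $j\in\{1,2\}$. Let $e$ be a unit vector with $\kappa:=\langle u_j,e\rangle\geq\nu^{-1}$. Then there is a linear operator $K$ on $\Sm_{n,m}$ such that:
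\begin{enumerate}[(i)]
\item $K(U_j-I)=I$;
\item $\|K\varphi\|_s\lesssim\|\varphi\|_{3s+4}$ for all $s$;
\item if $e=u_j/|u_j|$, then $\|K\varphi\|_s\lesssim\|\varphi\|_{s+4}$ for all $s$;
\item if $j=2$ and $\langle u_1,e\rangle=0$, then $K$ commutes with $U_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U:=U_j$, $T:=P_e$, $Q:=P_{ie}$ and $\kappa':=\langle u_j,ie\rangle$, so that $|\kappa'|\leq\nu$. Fix a smooth function $\theta$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. Define
\begin{equation}\label{eq:K}
K\varphi:=\sum_{\ell\in\Z}\big(\theta(T/\nu)-\mathbf 1_{\ell\geq0}\big)\,U^\ell\varphi.
\end{equation}
By \eqref{eq:shift}, the term of index $\ell$ equals
$$ Z_\ell:=U^\ell\,b_\ell(T)\varphi,\qquad b_\ell(t):=\theta\big((t+\ell\kappa)/\nu\big)-\mathbf 1_{\ell\geq0}. $$
On the support of $b_\ell$ we have $t+\ell\kappa\leq\nu$ if $\ell\geq0$, and $t+\ell\kappa\geq-\nu$ if $\ell<0$. In both cases $|\ell|\kappa\leq R(t):=|t|+\nu$. Since $\kappa\geq\nu^{-1}$ and $1\leq\nu\leq R(t)$, the following bounds hold on this support:
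\begin{equation}\label{eq:support}
|t+\ell\kappa|\leq2R(t),\qquad 1+|\ell|\leq2R(t)^2,\qquad|\ell\kappa'|\leq R(t)^3.
\end{equation}
Using \eqref{eq:shift} again,
$$ T^pQ^qZ_\ell=U^\ell\,(T+\ell\kappa)^p\,(Q+\ell\kappa')^q\,b_\ell(T)\varphi. $$
By \eqref{eq:commutator}, the operator $(Q+\ell\kappa')^q\,b_\ell(T)$ is a linear combination, with coefficients depending only on $q$, of the operators
$$ (\ell\kappa')^{q_1}\ n^{q_2}\,b_\ell^{(q_2)}(T)\ Q^{q_3},\qquad q_1+q_2+q_3=q. $$
The function $n^{q_2}b_\ell^{(q_2)}$ is uniformly bounded because $|n|\leq\nu$, and it vanishes off the support of $b_\ell$. Hence \eqref{eq:support} yields
$$ \nu^o\,\|T^pQ^qZ_\ell\|\lesssim\frac1{(1+|\ell|)^2}\sum_{q_1+q_3\leq q}\big\|R(T)^{o+p+3q_1+4}\,Q^{q_3}\varphi\big\|. $$
For $o+p+q\leq s$, the sum is $\lesssim\|\varphi\|_{3s+4}$ by \eqref{eq:norm}. So the series \eqref{eq:K} converges absolutely in every Sobolev norm, and (ii) holds. In case (iii) we have $\kappa'=0$. Only the terms with $q_1=0$ occur, and the sum is $\lesssim\|\varphi\|_{s+4}$.

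Shifting the index in \eqref{eq:K} gives
$$ K(U-I)\varphi=\sum_{\ell\in\Z}\big(\mathbf 1_{\ell\geq0}-\mathbf 1_{\ell\geq1}\big)U^\ell\varphi=\varphi, $$
which is (i). In case (iv), $U_1$ commutes with $T$ by \eqref{eq:shift} and it commutes with $U_2$. It therefore commutes with each term of \eqref{eq:K}.
\end{proof}

The vectors $u_1$ and $u_2$ can be almost parallel, so a single choice of $e$ will not give both (iii) and (iv). We use a tame inverse to define the solution and a commuting inverse to estimate the remainder.

\begin{lemma}[Scalar splitting]\label{lem:scalar}
For every pair $\varphi=(\varphi_1,\varphi_2)$ of smooth functions with zero mean, there is a smooth function $h$ with zero mean such that, for all $s\geq0$,
$$ \|h\|_s\lesssim\|\varphi\|_{s+4},\qquad\|\varphi-\partial h\|_s\lesssim\|\partial\varphi\|_{3s+28}. $$
If $\varphi$ is real, then $h$ can be taken real.
\end{lemma}

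\begin{proof}
By orthogonality it suffices to treat each $\Hi_{n,m}$ separately, with uniform constants. The last assertion then follows by taking real parts. Write $\psi:=\varphi-\partial h$ and note that $\partial\psi=\partial\varphi$.

On $\Hi_{0,0}$, choose for each $k\neq0$ an index $j$ that maximizes $|\lambda_j(k)-1|$, and set
$$ \hat h(k):=\hat\varphi_j(k)/(\lambda_j(k)-1). $$
Then $\hat\psi_j(k)=0$, and the other component of $\hat\psi(k)$ equals $\pm\widehat{\partial\varphi}(k)/(\lambda_j(k)-1)$. By Lemma~\ref{lem:diophantine}, both estimates hold with the loss of one derivative.

Now let $(n,m)\neq(0,0)$. Let $K_1$ be the operator of Lemma~\ref{lem:inverse} for $j=1$ and $e=u_1/|u_1|$. Let $K_2$ be the operator for $j=2$ and $e=\pm iu_1/|u_1|$, with the sign that makes $\kappa$ positive. The respective values of $\kappa$ are $|u_1|$ and $|\omega(u_1,u_2)|/|u_1|$. Both are at least $\nu^{-1}$ by Lemma~\ref{lem:shifts}. Put
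$$ h:=K_1\varphi_1,\qquad\Pi:=I-(U_1-I)K_1. $$
The bound on $h$ is Lemma~\ref{lem:inverse}(iii). Moreover, $\psi_1=\Pi\varphi_1$ and $\Pi(U_1-I)=0$. Since $K_2$ commutes with $U_1$,
$$ \varphi_1=K_2(U_2-I)\varphi_1=(U_1-I)K_2\varphi_2-K_2\,\partial\varphi. $$
Applying $\Pi$ gives $\psi_1=-\Pi K_2\,\partial\varphi$, and therefore
$$ \|\psi_1\|_s\lesssim\|K_2\,\partial\varphi\|_{s+4}\lesssim\|\partial\varphi\|_{3s+16}. $$
Finally,
$$ \psi_2=K_1(U_1-I)\psi_2=K_1\big(\partial\varphi+(U_2-I)\psi_1\big), $$
so that $\|\psi_2\|_s\lesssim\|\partial\varphi\|_{s+4}+\|\psi_1\|_{s+4}\lesssim\|\partial\varphi\|_{3s+28}$.
\end{proof}

\subsection{Vector fields}
It remains to pass from functions to vector fields and to deal with the averages.

\begin{proof}[Proof of Theorem~\ref{thm:splitting}]
Write $\varphi=\bar\varphi+\varphi^\circ$, where $\bar\varphi\in\g^2$ is the mean. As the $f_j$ preserve $\mu$, the mean of $\delta\varphi$ is $\delta\bar\varphi$. Thus $|\delta\bar\varphi|\lesssim|\delta\varphi|_0$ and $\|\delta\varphi^\circ\|_s\lesssim\|\delta\varphi\|_s$.

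\emph{The oscillating part.} By \eqref{eq:derivative}, both operators $\delta$ in \eqref{eq:delta} are triangular. The horizontal component of the output is $\partial$ applied to the horizontal component of the input. The vertical component of the output is $\partial$ applied to the vertical component of the input, plus a term that depends only on the horizontal component and is bounded by it in every Sobolev norm.

Apply Lemma~\ref{lem:scalar} to the horizontal component of $\varphi^\circ$. This gives a horizontal vector field $h'$ with $\|h'\|_s\lesssim\|\varphi\|_{s+4}$. The pair $\psi:=\varphi^\circ-\delta h'$ has zero mean, and its components satisfy
$$ \|\psi^{\mathrm{hor}}\|_s\lesssim\|\delta\varphi\|_{3s+28},\qquad\|\psi^{\mathrm{ver}}\|_s\lesssim\|\varphi\|_{s+4}. $$
From $\delta\psi=\delta\varphi^\circ$ and triangularity we get
$$ \|\partial\psi^{\mathrm{ver}}\|_s\lesssim\|\delta\varphi\|_s+\|\psi^{\mathrm{hor}}\|_s\lesssim\|\delta\varphi\|_{3s+28}. $$
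Apply Lemma~\ref{lem:scalar} to the three real components of $\psi^{\mathrm{ver}}$. This gives a vertical vector field $h''$, for which $\delta h''=\partial h''$. With $h:=h'+h''$ we obtain
$$ \|h\|_s\lesssim\|\varphi\|_{s+8},\qquad\|\varphi^\circ-\delta h\|_s\lesssim\|\delta\varphi\|_{9s+112}. $$
By \eqref{eq:sobolev}, $|h|_s\lesssim|\varphi|_{s+11}$ and $|\varphi^\circ-\delta h|_0\lesssim|\delta\varphi|_{139}$.

\emph{The mean.} Let $\xi_j\in\C$ be the horizontal component of $\bar\varphi_j$. By \eqref{eq:derivative},
$$ \delta\bar\varphi=-\big(0,\ \omega(a,\xi_2)+\omega(\xi_1,ia),\ \xi_2-i\xi_1\big). $$
Since $\omega(a,i\xi_1)=\omega(\xi_1,ia)=\langle a,\xi_1\rangle$, it follows that
$$ |\xi_2-i\xi_1|+|\langle a,\xi_1\rangle|\lesssim|\delta\bar\varphi|. $$
In particular, $\big||a+\xi_1|^2-N\big|\lesssim|\delta\bar\varphi|+|\bar\varphi|^2$. Put
$$ a':=\sqrt N\,\frac{a+\xi_1}{|a+\xi_1|}. $$
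Let $c_j\in\g$ have the horizontal component $\gamma_j(a'-a)$ and the same vertical component as $\bar\varphi_j$. Then $|c|\lesssim|\bar\varphi|$ and $|c-\bar\varphi|\lesssim|\delta\bar\varphi|+|\bar\varphi|^2$. The map $f_j\circ\Exp c_j$ is of the form \eqref{eq:maps}, with $a_j$ replaced by $\gamma_ja'$. Hence $f\circ\Exp c\in\F_N$. Adding the estimates for the two parts completes the proof.
\end{proof}

\section{Convergence of the iteration}\label{sec:iteration}

\subsection{Calculus inequalities}
Every smooth map that is $C^0$-close to the identity equals $\Exp\varphi$ for a unique $C^0$-small vector field $\varphi$. We have
\begin{equation}\label{eq:conjugation}
f_j^{-1}\circ\Exp\varphi\circ f_j=\Exp(\V_j\varphi),\qquad\Exp\varphi\circ\Exp\psi=\Exp(\varphi*\psi),
\end{equation}
where $\varphi*\psi:=\varphi\circ\Exp\psi+\psi+\frac12[\varphi\circ\Exp\psi,\psi]$. We use the following standard facts; see \cite[Part II]{Hamilton}. If $|\varphi|_1$ and $|\psi|_1$ are small enough, then $\Exp\varphi$ is a diffeomorphism, with inverse of the form $\Exp\varphi^-$, and
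\begin{gather}
|\varphi*\psi|_s\lesssim|\varphi|_s+|\psi|_s,\qquad|\varphi^-|_s\lesssim|\varphi|_s,\qquad|\varphi*\psi|_1\leq|\varphi|_1+C|\psi|_1,\label{eq:tame}\\
|\varphi*\psi-\varphi-\psi|_s\lesssim|\varphi|_{s+1}|\psi|_s\quad\text{if }|\psi|_s\leq1,\qquad|\varphi^-+\varphi|_0\lesssim|\varphi|_1^2.\label{eq:quadratic}
\end{gather}
For $0\leq s'\leq s$ with $s>0$, we have the interpolation inequality
\begin{equation}\label{eq:interpolation}
|\varphi|_{s'}\lesssim|\varphi|_0^{1-s'/s}\,|\varphi|_s^{s'/s}.
\end{equation}
There are also linear smoothing operators $S_t$, $t\geq1$, such that for $0\leq s'\leq s$,
\begin{equation}\label{eq:smoothing}
|S_th|_s\lesssim t^{s-s'}|h|_{s'},\qquad|h-S_th|_{s'}\lesssim t^{s'-s}|h|_s.
\end{equation}

\subsection{A single step}
Set $\tau:=\sigma+1$ and $r:=12\tau$. We have not tried to make these numbers small.

\begin{lemma}\label{lem:step}
There is an $\varepsilon_0>0$, depending only on $N$, with the following property. Let $f\in\F_N$, let $F=f\circ\Exp\varphi$ be a commuting smooth pair with $|\varphi|_\tau\leq\varepsilon_0$, and let $t\geq1$. Then there exist a smooth vector field $g$, a constant pair $c$ with $f':=f\circ\Exp c\in\F_N$, and a smooth pair $\varphi'$ such that
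$$ (\Exp g)^{-1}\circ F_j\circ\Exp g=f'_j\circ\Exp\varphi'_j,\qquad j=1,2, $$
and:
\begin{enumerate}[(i)]
\item $|c|\lesssim|\varphi|_0$, and $|g|_s\lesssim|\varphi|_{s+\sigma}$ for all $s$;
\item $|\varphi'|_0\lesssim|\varphi|_\tau^2+t^{\sigma-r}|\varphi|_r$;
\item $|\varphi'|_s\lesssim t^\sigma|\varphi|_s$ for all $s\geq\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $F$ and $f$ commute, so \eqref{eq:conjugation} gives $(\V_2\varphi_1)*\varphi_2=(\V_1\varphi_2)*\varphi_1$. By \eqref{eq:quadratic},
\begin{equation}\label{eq:almostcocycle}
|\delta\varphi|_\sigma\lesssim|\varphi|_\tau^2.
\end{equation}
Take $h$ and $c$ from Theorem~\ref{thm:splitting} and put $g:=S_th$. Then (i) holds. In particular, $|g|_1\lesssim|\varphi|_\tau$ is small, and $\Exp g$ is a diffeomorphism. By \eqref{eq:conjugation}, the conjugated pair has the stated form with
\begin{equation}\label{eq:newphi}
\varphi'_j=(-c_j)*(\V_jg)^-*\varphi_j*g.
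\end{equation}
All four factors have $C^1$ norm $\lesssim|\varphi|_\tau$. By \eqref{eq:quadratic}, up to an error that is $\lesssim|\varphi|_\tau^2$ in $C^0$, the pair $\varphi'$ equals
$$ \varphi-\delta g-c=(\varphi-\delta h-c)+\delta(h-S_th). $$
The first term is $\lesssim|\varphi|_\tau^2$ by Theorem~\ref{thm:splitting} and \eqref{eq:almostcocycle}. The second is $\lesssim t^{\sigma-r}|h|_{r-\sigma}\lesssim t^{\sigma-r}|\varphi|_r$ by \eqref{eq:smoothing}. This proves (ii). For $s\geq\sigma$ we have $|g|_s\lesssim t^\sigma|h|_{s-\sigma}\lesssim t^\sigma|\varphi|_s$. Hence (iii) follows from \eqref{eq:newphi} and \eqref{eq:tame}.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_0$ be large and put $t_{k+1}:=t_k^{3/2}$. If $F$ is close enough to $f$, then $F=f\circ\Exp\varphi^0$ with $|\varphi^0|_r\leq t_0^{-3\tau}$. Starting from $f^0:=f$, we apply Lemma~\ref{lem:step} to $f^k\circ\Exp\varphi^k$ with $t=t_k$, and call the output $g^k$, $c^k$, $f^{k+1}$ and $\varphi^{k+1}$. We claim that this is possible for all $k$ and that
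\begin{equation}\label{eq:induction}
|\varphi^k|_0\leq t_k^{-3\tau},\qquad|\varphi^k|_r\leq t_k^{3\tau}.
\end{equation}
Suppose that \eqref{eq:induction} holds for some $k$. Since $r=12\tau$, interpolation gives $|\varphi^k|_\tau\lesssim t_k^{-5\tau/2}$. So the lemma applies, and
$$ |\varphi^{k+1}|_0\lesssim t_k^{-5\tau}+t_k^{-8\tau},\qquad|\varphi^{k+1}|_r\lesssim t_k^{4\tau}. $$
As $t_{k+1}^{3\tau}=t_k^{9\tau/2}$, this proves \eqref{eq:induction} for $k+1$ once $t_0$ is large. Here we use that the implied constants do not depend on $f^k\in\F_N$. We also obtain
\begin{equation}\label{eq:small}
|g^k|_1+|c^k|\lesssim t_k^{-5\tau/2}.
\end{equation}

Next we control the higher derivatives. From now on, the constants $C_s$ may depend on $F$ but not on $k$. Fix $s\geq\sigma$. By Lemma~\ref{lem:step}(iii) and the bound $t_0t_1\cdots t_{k-1}\leq t_k^2$,
$$ |\varphi^k|_{3s}\leq C_s^{\,k+1}\,t_k^{2\sigma}\leq C_s'\,t_k^{3\tau}. $$
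Interpolating with \eqref{eq:induction} gives $|\varphi^k|_s\leq C_st_k^{-\tau}$. By Lemma~\ref{lem:step}(i), it follows that $|g^k|_s\leq C_st_k^{-\tau}$ for every $s$.

Put $\eta^0:=0$ and $\eta^{k+1}:=\eta^k*g^k$, so that
\begin{equation}\label{eq:partial}
F_j\circ\Exp\eta^k=\Exp\eta^k\circ f^k_j\circ\Exp\varphi^k_j.
\end{equation}
By \eqref{eq:tame} and \eqref{eq:small}, we have $|\eta^k|_1\lesssim t_0^{-5\tau/2}$ for all $k$, and each norm $|\eta^k|_s$ grows at most exponentially in $k$. For large $k$, \eqref{eq:quadratic} gives
$$ |\eta^{k+1}-\eta^k|_s\leq C_s\big(1+|\eta^k|_{s+1}\big)\,t_k^{-\tau}. $$
This is summable, because $t_k$ grows doubly exponentially. Thus $\eta^k$ converges in $C^\infty$ to a $C^1$-small vector field $\eta$, and $H:=\Exp\eta$ is a smooth diffeomorphism. By \eqref{eq:small}, the pairs $f^k$ converge to some $f'\in\F_N$. Letting $k\to\infty$ in \eqref{eq:partial} yields $F_j\circ H=H\circ f'_j$. Finally, $t_0$ can be taken arbitrarily large as $F\to f$ in $C^r$. This gives the last assertion of the theorem.
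\end{proof}

\begin{remark}
The perturbation $F$ was not assumed to preserve a volume. That it preserves the smooth volume $H_*\mu$ is part of the conclusion.
\end{remark}

\part{Applications: Stable minimality and a locally rigid crystallographic action}

By Theorem~\ref{thm:main}, any conjugacy-invariant property that is shared by all members of $\F_N$ is stable. We first identify such properties. We then add a finite symmetry group, which removes the parameters of the family.

\section{Stable minimality and stable unique ergodicity}\label{sec:stable}

\subsection{Dynamics of the affine actions}

\begin{proposition}\label{prop:dynamics}
Suppose that $N$ is not a sum of two squares. Then every action in $\F_N$ is free, minimal and uniquely ergodic, and has zero entropy.
\end{proposition}

\begin{proof}
For $\gamma=p+iq\neq0$, the map $f_1^pf_2^q$ acts on the base as the translation by $\gamma a$. By \eqref{eq:arithmetic}, $\gamma a\notin\Z[i]$, so the action is free. In the frame, the derivative of this map is a constant matrix $D$ with $(D-I)^2=0$. The derivatives of its iterates thus grow at most linearly, and its entropy vanishes.

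For unique ergodicity we follow Furstenberg's argument for group extensions \cite{Furstenberg}. Let $\lambda$ be an invariant probability measure. By Lemma~\ref{lem:diophantine}, its projection to the base has no nonzero Fourier coefficient other than the constant one. Hence $\lambda$ and $\mu$ agree on functions of the base.

Let $\varphi\in\Sm_{n,m}$ with $(n,m)\neq(0,0)$, and put $\varphi_L:=L^{-1}\sum_{\ell=0}^{L-1}U_1^\ell\varphi$. The function $|\varphi_L|^2$ is constant on fibers, so
$$ \Big|\int\varphi\,\dd\lambda\Big|^2=\Big|\int\varphi_L\,\dd\lambda\Big|^2\leq\int|\varphi_L|^2\,\dd\lambda=\|\varphi_L\|^2. $$
The operator $U_1$ has no nonzero fixed vector in $\Hi_{n,m}$. Indeed, take $e=u_1/|u_1|$. By \eqref{eq:shift}, the spectral measure of $P_e$ in a fixed vector is a finite measure on $\R$ that is invariant under the translation by $|u_1|>0$, so it is zero. The mean ergodic theorem now gives $\|\varphi_L\|\to0$, and hence $\int\varphi\,\dd\lambda=0$. The spaces $\Sm_{n,m}$ span a dense subspace of $C(M)$, so $\lambda=\mu$.

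Every nonempty closed invariant set carries an invariant probability measure, and $\mu$ has full support. The action is therefore minimal.
\end{proof}

\subsection{An arithmetic dichotomy}

\begin{theorem}[Stable minimality]\label{thm:stable}
Let $N$ be a positive integer and let $f\in\F_N$.
\begin{enumerate}[(i)]
\item If $N$ is not a sum of two squares, then every smooth $\Z^2$-action sufficiently $C^r$-close to $f$ is free, minimal and uniquely ergodic, preserves a smooth volume, and has zero entropy.
\item If $N$ is a sum of two squares, then $f$ is neither stably minimal nor stably uniquely ergodic.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:dynamics}. For (ii), let $N=|l|^2$ with $l\in\Z[i]$. The points $a=lu$, with $u\in\mathbb{Q}(i)$ and $|u|=1$, are dense in the circle $|a|^2=N$. For such $a$, all orbits in the base are finite. Their preimages are pairwise disjoint closed invariant subsets of $M$, and each of them carries an invariant probability measure.
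\end{proof}

\begin{corollary}\label{cor:Zk}
For every $k\geq2$, the group $\Z^k$ has a free, real-analytic action on $M$ that has zero entropy and is stably minimal and stably uniquely ergodic.
\end{corollary}

\begin{proof}
Take $f\in\F_3$ and add $k-2$ vertical translations that generate a free abelian subgroup of rank $k-2$ of the vertical torus. The resulting action is free and has zero entropy, as in Proposition~\ref{prop:dynamics}. In any small perturbation, the first two generators already act minimally and have a unique invariant probability measure. The other generators commute with them, and hence preserve that measure.
\end{proof}

\section{Case study: the symmetry group of the square lattice}\label{sec:crystal}

Let $\Delta$ be the dihedral group of order eight, acting on $\Z[i]$ by $\gamma\mapsto i\gamma$ and $\gamma\mapsto\bar\gamma$. Let $W:=\Z[i]\rtimes\Delta$. Take $a:=\sqrt3$, and for $\gamma=p+iq$ define
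$$ \rho(\gamma)(z,w,y):=\left(z+a\gamma,\ \ w+\tfrac12\omega(a\gamma,z)+\tfrac32pq,\ \ y+\gamma z+\tfrac12a\gamma^2\right). $$
A direct computation shows that $\rho(\gamma)\rho(\gamma')$ and $\rho(\gamma+\gamma')$ differ by the vertical translation by $(0,-3qp',0)$, where $\gamma'=p'+iq'$. This translation is trivial on $M$. So $\rho$ is an action of $\Z[i]$, and $(\rho(1),\rho(i))\in\F_3$.

Let the two generators of $\Delta$ act by
$$ (z,w,y)\mapsto(iz,\,w,\,-y)\qquad\text{and}\qquad(z,w,y)\mapsto(\bar z,\,-w,\,\bar y). $$
These are automorphisms of $G$ that preserve $\Gamma$. They conjugate $\rho(\gamma)$ to $\rho(i\gamma)$ and to $\rho(\bar\gamma)$, respectively; the second identity uses that $a$ is real. We have thus defined an action $\rho$ of $W$ on $M$. It is faithful, since it is already faithful on the base.

\begin{theorem}[Local rigidity with zero entropy]\label{thm:crystal}
The action $\rho$ of $W$ is minimal and uniquely ergodic, has zero entropy, and is locally rigid.
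\end{theorem}

We use the following theorem of Weil \cite{Weil}. Let $\rho$ be a homomorphism from a finitely generated group $W$ to a Lie group with Lie algebra $\mathfrak l$. If $H^1(W,\mathfrak l)=0$ for the adjoint action, then every homomorphism close to $\rho$ is conjugate to $\rho$.

The Lie group in question is the group $\mathrm{Aff}(M)$ generated by the left translations and by the automorphisms of $G$ that preserve $\Gamma$. Its identity component consists of the translations, and its Lie algebra is $\g$. The adjoint action of $f_j$ is $D_j$, by \eqref{eq:derivative}.

\begin{lemma}\label{lem:H1}
For the action $\rho$ we have $H^1(W,\g)=0$.
\end{lemma}

\begin{proof}
Let $\beta:W\to\g$ be a cocycle. As $\Delta$ is finite, we may subtract a coboundary and assume that $\beta$ vanishes on $\Delta$. The restriction of $\beta$ to $\Z[i]$ is then $\Delta$-equivariant. Its horizontal component is a homomorphism $\Z[i]\to\C$ that commutes with multiplication by $i$ and with conjugation. So it equals $\gamma\mapsto\lambda\gamma$ for some $\lambda\in\R$.

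The cocycle identity gives $(D_1-I)\beta(i)=(D_2-I)\beta(1)$. The $w$-component of this equation reads $\omega(a,i\lambda)=\omega(ia,\lambda)$, that is, $a\lambda=-a\lambda$. Hence $\lambda=0$, and $\beta$ restricts to a homomorphism from $\Z[i]$ to the vertical subspace. The half-turn in $\Delta$ acts as $-1$ on $\Z[i]$ and as the identity on the vertical subspace. Equivariance therefore forces $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crystal}]
The first three properties follow from Proposition~\ref{prop:dynamics}, since $\Z[i]$ has finite index in $W$.

Let $\rho'$ be an action of $W$ that is $C^r$-close to $\rho$. We conjugate it by the diffeomorphism of Theorem~\ref{thm:main}. After this, $f':=(\rho'(1),\rho'(i))$ lies in $\F_3$ and is close to $(\rho(1),\rho(i))$. Also, $\rho'(g)$ is still $C^0$-close to $\rho(g)$ for each $g\in\Delta$. We claim that $\rho'(g)$ is affine.

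Write $\rho'(g)=\Exp h\circ\rho(g)$ with $h$ small, and put
$$ f''_j:=\rho(g)\circ\rho'(\gamma_j')\circ\rho(g)^{-1}, $$
where $\gamma'_j\in\Z[i]$ is the image of $\gamma_j$ under $g^{-1}$. The relations of $W$ give
\begin{equation}\label{eq:intertwine}
f'_j\circ\Exp h=\Exp h\circ f''_j.
\end{equation}
The maps $f''_1,f''_2$ preserve $\mu$, and they generate a minimal action by Proposition~\ref{prop:dynamics}. Both $f'_j$ and $f''_j$ differ from $\rho(\gamma_j)$ by a small translation. So $f''_j$ is of the form \eqref{eq:maps}, and $f'_j=\Exp v_j\circ f''_j$ for a small constant $v_j\in\g$. Let $D''_j$ be the matrix \eqref{eq:derivative} of $f''_j$. Since $h$ and $v_j$ are small, \eqref{eq:intertwine} is equivalent to the identity
$$ h\circ f''_j=v_j\cdot(D''_jh) $$
between $G$-valued functions.

The horizontal component of this identity says that $h^{\mathrm{hor}}\circ f''_j-h^{\mathrm{hor}}$ is constant. Integration against $\mu$ shows that the constant is zero. By minimality, $h^{\mathrm{hor}}$ is constant. The vertical component now says that $h^{\mathrm{ver}}\circ f''_j-h^{\mathrm{ver}}$ is constant, and the same argument shows that $h^{\mathrm{ver}}$ is constant. This proves the claim.

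Thus $\rho'$ is a homomorphism from $W$ to $\mathrm{Aff}(M)$, and on the generators it differs from $\rho$ by small translations. By Lemma~\ref{lem:H1} and Weil's theorem, it is conjugate to $\rho$ by an affine map.
\end{proof}

\section{Conclusions \& future work}\label{sec:conclusions}

We have shown that actions of abelian and virtually abelian groups can be stable under all smooth perturbations while having zero entropy. One arithmetic fact, namely that the form $3|k|^2-|l|^2$ has no nontrivial zero in Gaussian integers, does two jobs in the proof. It makes every admissible frequency Diophantine, and it keeps the two shifts independent in every vertical mode. Because of this, the usual iteration can be run without any hypothesis on the perturbation other than smallness. Theorem~\ref{thm:stable} shows that the arithmetic condition is also necessary for stable minimality in this family.

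Several questions are left open. For $\Z^2$ itself we proved rigidity relative to a seven-dimensional family, and we needed a finite extension to remove the parameters. We do not know whether a minimal $\Z^k$-action with zero entropy can be locally rigid in the strict sense. We also do not know whether our action is stably minimal in the $C^1$ topology, which for a single diffeomorphism is excluded by the closing lemma \cite{Pugh}. Finally, it would be of interest to find the least dimension in which a stably minimal $\Z^2$-action exists.

\end{document}
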